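\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\hO}{\widehat{\mathcal{O}}^{+}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\et}{\text{\rm \'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Unbounded torsion in Kodaira vanishing]{Kodaira vanishing on regular schemes of mixed characteristic fails by unbounded torsion}
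\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a regular scheme, projective and flat over $\Z_p$, of relative dimension $d$, and let $L$ be an ample line bundle on $X$. For $i>0$, the groups $H^i(X,\omega_X\otimes L)$ are finite. We show that their exponent admits no bound in terms of $p$ and $d$ as soon as $d\geq 3$. For semi-ample and big line bundles, we show that a bound exists in degree $i$ if and only if $i\geq d-1$. It follows that the degrees of the covers in Bhatt's vanishing theorem are divisible by arbitrarily large powers of $p$, in fixed dimension. The torsion classes are the Hodge--Tate obstructions of differential forms modulo $p^n$, which we obtain from complete families of smooth curves whose Kodaira--Spencer class vanishes modulo $p^n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction and reduction to two statements}

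Let $p$ be a prime number. We call \emph{regular model of relative dimension $d$} a regular integral scheme $X$, projective and flat over $\Z_p$, whose generic fibre has dimension $d$. We denote its dualizing sheaf by $\omega_X$. If $L$ is an ample line bundle on $X$, Kodaira's theorem on the generic fibre says that $H^i(X,\omega_X\otimes L)$ is a finite $p$-group for $i>0$. Our main result concerns the exponent of these groups.

\begin{thm}\label{Main}
For all integers $r\geq1$ and $d\geq3$, there exist a regular model $X$ of relative dimension $d$ and an ample line bundle $L$ on $X$ such that $H^1(X,\omega_X\otimes L)$ contains an element of order $p^r$.
\end{thm}

Kodaira's theorem is false in characteristic $p$ \cite{Ra78}, and several substitutes are available in mixed characteristic. By Deligne, Illusie and Raynaud \cite{DI87}, the groups above vanish when $X$ is smooth over an unramified extension of $\Z_p$ and $d\leq p$. Ishizuka and Yoshikawa \cite{IY26} prove related vanishing theorems for smooth schemes over Witt vectors, under a splitting hypothesis on the Hodge--Tate complex. In general the groups need not vanish, an observation which we believe is due to Totaro. Bhatt \cite{Bh20} proved, however, that the dual torsion classes always die on a finite cover.

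A different kind of substitute is an explicit power of $p$ which kills the error term. Gabber and Li \cite{GL25} bound in this way the exponent of crystalline torsion by that of \'etale torsion, with a constant which depends on the degree and on the ramification index. In characteristic $p$, vanishing theorems for truncated Witt vectors hold up to a power of $p$ which is independent of their length (\cite{Ba25}, \cite{BBP26}). This leads to the question whether Kodaira vanishing holds on all regular models of a given dimension up to a fixed power of $p$. We have not seen this question stated as a conjecture. The known pathologies over ramified bases, such as those of \cite{Li20}, do not decide it, since non-vanishing on the special fibre gives no information on exponents. Theorem \ref{Main} answers it in the negative.

\subsection{}
The same question can be asked for a line bundle $L$ which is semi-ample on $X$ and big on the generic fibre; we then say that $L$ is \emph{semi-ample and big}. The groups are still finite for $i>0$, by the Kawamata--Viehweg theorem \cite{EV92}. In this setting we can give the answer in every degree.

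\begin{thm}\label{Degrees}
Let $d\geq2$ be an integer.

{\rm (i)} Let $1\leq i\leq d-2$ and $r\geq1$. There exist a regular model $X$ of relative dimension $d$, strictly semi-stable over the ring of integers of a finite extension of $\Q_p$, and a semi-ample and big line bundle $L$ on $X$, such that $H^i(X,\omega_X\otimes L)$ contains an element of order $p^r$.

{\rm (ii)} For every regular model $X$ of relative dimension $d$ and every semi-ample and big line bundle $L$ on $X$, we have
\[ p^2\,H^{d-1}(X,\omega_X\otimes L)=0,\qquad H^d(X,\omega_X\otimes L)=0. \]
\end{thm}

Assertion (ii) is a short deduction from theorems of Bhatt, Ax and Andr\'e. We include it because it shows that the ranges of $d$ in Theorem \ref{Main} and of $i$ in assertion (i) cannot be enlarged.

Theorem \ref{Main} has the following consequences for Grauert--Riemenschneider vanishing and for Bhatt's covers.

\begin{cor}\label{Conseq}
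Let $r\geq1$ be an integer.

{\rm (i)} There exists a projective birational morphism $\pi:V\to S$ of flat $\Z_p$-schemes of finite type and of dimension $5$, with $V$ regular and $S$ affine, such that $R^1\pi_*\omega_V$ has a section of order $p^r$.

{\rm (ii)} There exist a regular model $X$ of relative dimension $3$ and an ample line bundle $L$ on $X$ with the following property: if an alteration $f:Y\to X$ kills the torsion subgroup of $H^3(X,L^{-1})$, then $p^r$ divides $\deg f$.
\end{cor}

Here and below, we use Grothendieck duality in the form
\begin{equation}\label{dual}
H^j(X,L^{-1}\otimes\Q_p/\Z_p)\simeq\Hom\bigl(H^{d-j}(X,\omega_X\otimes L),\Q_p/\Z_p\bigr).
\end{equation}

\begin{proof}
Take $X$ and $L$ as in Theorem \ref{Main}, with $d=3$. For (i), let $V$ be the relative spectrum of $\bigoplus_{j\geq0}L^j$, and let $S=\Spec H^0(V,\sO_V)$ be the cone over $X$. Then $H^1(V,\omega_V)=\bigoplus_{j\geq1}H^1(X,\omega_X\otimes L^j)$.

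Since $H^2(X,L^{-1})$ is finite, the torsion subgroup of $H^3(X,L^{-1})$ is the group $H^2(X,L^{-1}\otimes\Q_p/\Z_p)$. By \eqref{dual}, it contains an element of order $p^r$. So (ii) follows from the fact that $\deg f$ annihilates the kernel of $f^*$. For $Y$ regular, this is \cite[Th.~3.2]{BER12}, which is proved by means of a trace morphism. The same argument applies to any $Y$. Indeed, $P=Rf_*\sO_Y$ is a perfect complex of rank $\deg f$, because $X$ is regular. The unit, the multiplication and the trace define morphisms $\sO_X\to P\to R\mathcal{H}om(P,P)\to\sO_X$, and their composition is multiplication by $\deg f$.
\end{proof}

\subsection{}\label{Data}
Let $K$ be a finite extension of $\Q_p$, with ring of integers $R$, and let $X$ be a regular model which is an $R$-scheme. We denote its cotangent complex by $\LL_{X/R}$. For a complex $M$, we write $M/p^n$ for $M\otimes^{\mathbf L}_{\Z}\Z/p^n$. We say that a line bundle $L$ on $X$ is \emph{$n$-cotangent} if the following conditions hold:

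\smallskip
a) $L_K$ is big, and $L^m$ is globally generated for some $m>1$ prime to $p$.

b) There exist a morphism $\theta:L\to\LL_{X/R}/p^n$ in $D(\sO_X)$ and a point $x$ of the special fibre, such that $X$ is smooth over $R$ at $x$, and $\theta$ induces an injection $L\otimes k(x)\to\Omega^1_{X/R}\otimes k(x)$.
\smallskip

In characteristic $0$ and in dimension at least $2$, a big line bundle has no non-zero map to $\Omega^1$, by Bogomolov's theorem. Condition b) asks for such a map modulo $p^n$. Our unboundedness results reduce to the next two statements.

\begin{thm}\label{Criterion}
Let $X$ be as in \ref{Data}, of relative dimension $d\geq3$, and let $L$ be an $n$-cotangent line bundle on $X$. Then $H^{d-2}(X,\omega_X\otimes L)$ contains an element of order $p^{n-1}$.
\end{thm}

\begin{thm}\label{Existence}
Let $n\geq1$ be an integer.

{\rm (i)} For every $d\geq2$, there exist $R$ and $X$ as in \ref{Data}, with $X$ strictly semi-stable of relative dimension $d$ over $R$, and an $n$-cotangent line bundle on $X$.

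{\rm (ii)} There exist $R$ and $X$ as in \ref{Data}, with $X$ of relative dimension $3$, and an ample $n$-cotangent line bundle on $X$.
\end{thm}

\noindent\textit{Proof of Theorems \ref{Main} and \ref{Degrees} {\rm (i)}, assuming Theorems \ref{Criterion} and \ref{Existence}.}
Take $n=r+1$. Theorems \ref{Criterion} and \ref{Existence} give Theorem \ref{Main} for $d=3$, and Theorem \ref{Degrees} (i) for $d=i+2$. To increase the dimension by $e$, replace $(X,L)$ by $(X\times\PP^e,L\boxtimes\sO(e+1))$. This preserves all the hypotheses, and does not change the groups $H^i(X,\omega_X\otimes L)$.
\hfill$\Box$

\subsection{}
We prove Theorem \ref{Criterion} in Section \ref{SecHodge}. The torsion class is the obstruction to lifting $\theta$ to the absolute cotangent complex, after base change to an algebraically closed field. If this obstruction vanished, $p$-adic Hodge theory would turn $\theta$ into a non-invariant class in the first \'etale cohomology group of a cyclic cover, and the Lefschetz theorem leaves no room for such a class. The use of cyclic covers and of the Lefschetz theorem goes back to Ramanujam's proof of Kodaira vanishing \cite{Ra72}, developed in \cite{EV92}. The $p$-adic results we need are due to Scholze \cite{Sc13} and to Bhatt, Morrow and Scholze \cite{BMS18}.

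Sections \ref{SecFam} to \ref{SecAmple} contain the proof of Theorem \ref{Existence}. It follows an idea of Szpiro \cite{Sz79}, who produced pathological surfaces in characteristic $p$ by pulling back a Kodaira fibration under Frobenius. In place of Frobenius, we use an alteration whose differential is divisible by $p^n$. Such alterations are familiar from the work of Beilinson \cite{Be12} and Bhatt \cite{Bh15}. Theorem \ref{Degrees} (ii) is proved in Section \ref{SecTop}.

Our examples have singular special fibres. We do not know whether a bound independent of $R$ exists for schemes which are \emph{smooth} over $R$.

\medskip
\noindent\textbf{General conventions}

1) Alterations and strictly semi-stable schemes are understood as in \cite{dJ96}. We write \emph{snc divisor} for a divisor with strict normal crossings on a regular scheme.

2) We denote by $C$ the completion of an algebraic closure of $K$, by $\fo$ its ring of integers, by $\fm$ the maximal ideal of $\fo$, and by $\zeta_p\in\fo$ a primitive $p$-th root of unity. Valuations are normalized by $v(p)=1$.

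3) When discussing ampleness, we use additive notation and rational coefficients for line bundles, and we omit pull-backs from the notation.

\section{Differential forms modulo $p^n$ and $p$-adic Hodge theory}\label{SecHodge}

In this section we prove Theorem \ref{Criterion}. We first recall how the absolute cotangent complex is related to the cohomology of the generic fibre.

\subsection{}\label{Alpha}
The $p$-adic completion of $\LL_{\fo/\Z_p}$ is isomorphic to $\fo[1]$ \cite[\S 8.2]{BMS18}, and we fix such an isomorphism. For a flat $\fo$-scheme $Z$ of finite type, the transitivity triangle then takes the form
\begin{equation}\label{triangle}
(\sO_Z/p^N)[1]\longrightarrow\LL_{Z/\Z_p}/p^N\longrightarrow\LL_{Z/\fo}/p^N\xrightarrow{\ \partial\ }(\sO_Z/p^N)[2].
\end{equation}
These triangles are compatible with the injections $\Z/p^n\to\Z/p^N$ given by multiplication by $p^{N-n}$.

Let $Z^{\ad}$ be the adic generic fibre of the $p$-adic completion of $Z$, endowed with its pro-\'etale topology, and let $\hO$ be its completed integral structure sheaf. Since $Z^{\ad}$ is locally perfectoid for this topology, we have $\LL_{\hO/\fo}/p=0$. Hence $\LL_{\hO/\Z_p}/p^N\simeq(\hO/p^N)[1]$. As in \cite[\S 8.2]{BMS18}, functoriality of the cotangent complex for the morphism of ringed topoi $(Z^{\ad},\hO)\to(Z,\sO_Z)$ gives an $\fo$-linear map
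\[ \alpha_Z:H^0(Z,\LL_{Z/\Z_p}/p^N)\longrightarrow H^1(Z^{\ad},\hO/p^N). \]
It is functorial in $Z$, and its definition does not require $Z$ to be smooth.

If $U=\Spec A$ is smooth over $\fo$, then \eqref{triangle} identifies the source of $\alpha_U$ with $\Omega^1_{A/\fo}/p^N$.

\begin{lem}\label{Local}
If $U=\Spec A$ is \'etale over a split torus over $\fo$, the kernel of $\alpha_U$ is annihilated by $\zeta_p-1$.
\end{lem}

\begin{proof}
Let $\sK=R\Gamma(U^{\ad},\hO)$. The map $\alpha_U$ is obtained by reducing modulo $p^N$ a morphism $\widehat{\LL}_{A/\Z_p}[-1]\to\sK$, where the hat denotes $p$-adic completion. By \cite[Prop.~8.15]{BMS18}, this morphism is the composition of an isomorphism onto $\tau^{\leq1}L\eta_{\zeta_p-1}\sK$ and of the canonical map from the latter to $\sK$. By \cite[Lemma 6.4]{BMS18}, we have
\[ H^1(L\eta_{\zeta_p-1}\sK)\simeq H^1(\sK)/H^1(\sK)[\zeta_p-1], \]
and the canonical map from this module to $H^1(\sK)$ is multiplication by $\zeta_p-1$. We therefore have maps
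\[ \widehat{\Omega}^1_{A/\fo}\longrightarrow H^1(\sK)\longrightarrow H^1(\sK)/H^1(\sK)[\zeta_p-1]\simeq\widehat{\Omega}^1_{A/\fo} \]
whose composition is multiplication by $\zeta_p-1$. Now $\alpha_U$ is the reduction of the first map modulo $p^N$, followed by the injection $H^1(\sK)/p^NH^1(\sK)\to H^1(\sK/p^N)$. This gives the claim.
\end{proof}

\begin{lem}\label{Global}
Let $Z$ be a projective flat $\fo$-scheme such that $Z_C$ is smooth of pure dimension $\geq2$. Let $D\subset Z_C$ be an effective divisor which is semi-ample, and big on each connected component. Let $\sigma$ be an $\fo$-automorphism of $Z$ which restricts to the identity on $D$. Then
\[ \fm\cdot(\sigma^*-1)\,H^1(Z^{\ad},\hO/p^N)=0. \]
\end{lem}

\begin{proof}
Let $T$ be a connected finite \'etale cover of a component of $Z_C$, and let $D_T$ be the inverse image of $D$. A multiple of $D_T$ is the pull-back of an ample effective divisor on a normal projective variety of dimension $\geq2$, under a birational morphism with connected fibres. Thus $D_T$ is non-empty and connected \cite[III, Cor.~7.9]{Ha77}. It follows that a $\Z/p^N$-torsor on $Z_C$ which has a section over $D$ is trivial. In other words, the restriction map
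\[ H^1_{\et}(Z_C,\Z/p^N)\longrightarrow H^1_{\et}(D,\Z/p^N) \]
is injective. Hence $\sigma$ acts trivially on its source.

By the primitive comparison theorem \cite[Th.~5.1]{Sc13} and induction on $N$, the kernel and the cokernel of the natural map
\[ H^1_{\et}(Z_C,\Z/p^N)\otimes\fo\longrightarrow H^1(Z^{\ad},\hO/p^N) \]
are annihilated by $\fm$. Since $\sigma^*-1$ vanishes on the image of this map, the lemma is proved.
\end{proof}

\subsection{}\label{PfCrit}\textit{Proof of Theorem \ref{Criterion}.}
Let $m$, $\theta$ and $x$ be as in \ref{Data}, and let $p^c$ be the exponent of the finite group $H^{d-2}(X,\omega_X\otimes L)$. We must show that $c\geq n-1$.

We first lift a multiple of $\theta$. Let $X_{\fo}=X\otimes_R\fo$. By flat base change, $\theta$ defines a morphism $L\to\LL_{X_{\fo}/\fo}/p^n$. For $N\geq n$, let $\theta_N:L\to\LL_{X_{\fo}/\fo}/p^N$ be its image under the map induced by $p^{N-n}:\Z/p^n\to\Z/p^N$. The classes $\partial\circ\theta_N\in H^2(X_{\fo},L^{-1}/p^N)$ are compatible, and define an element of
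\[ \varinjlim_N H^2(X_{\fo},L^{-1}/p^N)=H^2(X,L^{-1}\otimes\Q_p/\Z_p)\otimes_R\fo. \]
By \eqref{dual}, this module is annihilated by $p^c$. We can therefore fix $N$ such that $\partial\circ p^c\theta_N=0$. By \eqref{triangle}, $p^c\theta_N$ lifts to a morphism
\[ \tilde\theta:L\longrightarrow\LL_{X_{\fo}/\Z_p}/p^N. \]

Next we pass to a cyclic cover. The sections of $L^m$ which do not vanish at $x$ form a non-empty $p$-adically open subset of $H^0(X_K,L^m)$, and this subset is Zariski dense. By Bertini's theorem in characteristic $0$, it contains a section $t$ whose divisor on $X_K$ is smooth. Let
\[ \rho:Z=\Spec_{X_{\fo}}\Bigl(\bigoplus_{j=0}^{m-1}L^{-j}\Bigr)\longrightarrow X_{\fo} \]
be the cover defined by $t$, and let $s$ be the tautological section of $\rho^*L$, so that $s^m=t$. The scheme $Z$ is projective and flat over $\fo$, and $Z_C$ is smooth. Let $\zeta\in\fo$ be a primitive $m$-th root of unity, and let $\sigma$ be the automorphism of $Z$ over $X_{\fo}$ such that $\sigma^*s=\zeta s$. Lemma \ref{Global} applies to $\sigma$ and to the divisor of $s$ on $Z_C$.

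Let $\eta\in H^0(Z,\LL_{Z/\Z_p}/p^N)$ be the composition
\[ \sO_Z\xrightarrow{\ s\ }\rho^*L\xrightarrow{\ \rho^*\tilde\theta\ }\rho^*\LL_{X_{\fo}/\Z_p}/p^N\longrightarrow\LL_{Z/\Z_p}/p^N. \]
Since $\rho\circ\sigma=\rho$, we have $\sigma^*\eta=\zeta\eta$, and hence $(\sigma^*-1)\alpha_Z(\eta)=(\zeta-1)\alpha_Z(\eta)$. As $m>1$ is prime to $p$, $\zeta-1$ is a unit. Lemma \ref{Global} now gives
\begin{equation}\label{almost}
\fm\cdot\alpha_Z(\eta)=0.
\end{equation}

Finally, we restrict this relation to the smooth locus. Let $z\in Z$ be a point above $x$. Since $t(x)\neq0$, $\rho$ is \'etale at $z$ and $s(z)\neq0$. In particular $Z$ is smooth over $\fo$ at $z$, and $z$ has an affine neighbourhood $U=\Spec A$ which is \'etale over a split torus. Let $w\in\Omega^1_{A/\fo}$ be a lifting of $\theta(s)\in\Omega^1_{A/\fo}/p^n$. By condition b), $w$ is part of a basis of $\Omega^1_{A/\fo}$ at $z$. The restriction of $\eta$ to $U$ is the class of $p^{c+N-n}w$. By \eqref{almost} and Lemma \ref{Local},
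\[ \fm\,(\zeta_p-1)\,p^{c+N-n}\,w\subset p^N\Omega^1_{A/\fo}. \]
The local ring $\sO_{Z,z}$ is faithfully flat over $\fo$, so this implies $\fm\,(\zeta_p-1)p^c\subset p^n\fo$. We conclude that
\[ c\geq n-\frac1{p-1}\geq n-1. \]
\hfill$\Box$

\begin{rmk}
The existence of an $n$-cotangent line bundle, for $d\geq2$ and $n$ large, forces $K$ to be wildly ramified. Indeed, let $\delta$ be a generator of the different of $K/\Q_p$. Since $\LL_{R/\Z_p}\simeq R/\delta$, the morphism $\delta\theta$ lifts to $\LL_{X/\Z_p}/p^n$, and hence to $\LL_{X_{\fo}/\Z_p}/p^n$. The argument above, with $N=n$ and with $\delta$ in place of $p^c$, gives $v(\delta)\geq n-1/(p-1)$. This explains why our examples are not seen by the method of \cite{DI87}.
\end{rmk}

\section{Complete families of smooth curves over $\Z_p$}\label{SecFam}

We call \emph{ample family} a smooth projective morphism $Y\to B$ whose fibres are geometrically connected curves of genus $\geq2$, such that $B$ is an integral, projective and flat $\Z_p$-scheme, and $\Omega^1_{Y/B}$ is an ample line bundle on $Y$. The scheme $Y$ is then integral. No regularity is required of $B$.

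We build such families by iterating the construction of Kodaira \cite{Ko67} and Parshin \cite{Pa68}. We give the details, because we need ampleness on the special fibre as well.

\begin{lem}\label{Nakai}
Let $Y\to B$ be an ample family, $T=Y\times_BY$, $p_1$ the first projection, and $\Delta\subset T$ the diagonal. For every rational number $0<c<1$, the class $P=p_1^*\Omega^1_{Y/B}+c\Delta$ is ample on $T$.
\end{lem}

\begin{proof}
It is enough to prove ampleness on the special fibre. Write $W=p_1^*\Omega^1_{Y/B}$. This class is nef, and $P|_\Delta=(1-c)\Omega^1_{Y/B}$ is ample. Thus $P$ has positive degree on the curves contained in $\Delta$, and non-negative degree on the other ones. So $P$ is nef.

We apply Nakai's criterion. Let $V$ be an integral closed subscheme of the special fibre, of dimension $e>0$. If $V\subset\Delta$, then $P^e\cdot V>0$. If $V$ meets $\Delta$ and is not contained in it, then
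\[ P^e\cdot V=P^{e-1}\cdot W\cdot V+c\,P^{e-1}\cdot(\Delta|_V). \]
The first term is non-negative because $P$ and $W$ are nef, and the second one is positive. Assume finally that $V\cap\Delta=\emptyset$. Each fibre of $p_1$ is an irreducible curve which meets $\Delta$, so $p_1|_V$ is finite. Hence $P|_V=W|_V$ is ample.
\end{proof}

\begin{prop}\label{Family}
For every $e\geq0$, there exists an ample family $Y\to B$ with $B$ of relative dimension $e$ over $\Z_p$.
\end{prop}

\begin{proof}
For $e=0$, take a Fermat curve over $\Z_p$ of degree $\geq4$ prime to $p$. Given an ample family $Y\to B$ of genus $g$, we construct an ample family whose base is finite and surjective over $Y$. This proves the proposition by induction.

Fix a prime $\ell\neq p$. View $T=Y\times_BY$ as a curve over $Y$ by the second projection, and embed it in its relative Jacobian by means of the section $\Delta$. Let $Z\to T$ be the pull-back of multiplication by $\ell$. Then $Z\to Y$ is a smooth projective curve with geometrically connected fibres, and it has a section. The inverse image $D\subset Z$ of $\Delta$ is finite \'etale of degree $\ell^{2g}$ over $Y$.

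As this degree is divisible by $\ell$, the scheme of $\ell$-th roots of $\sO(D)$ in $\Pic_{Z/Y}$ is finite, \'etale and surjective over $Y$. Let $B_1$ be one of its irreducible components, with its reduced structure. Since $Z\to Y$ has a section, there exist line bundles $M$ on $Z_{B_1}$ and $N$ on $B_1$ such that $M^\ell\simeq\sO(D)\otimes N$. Write $N$ as a quotient of two very ample line bundles, and pull back $B_1$ under the $\ell$-th power maps on the coordinates of the two corresponding projective spaces. Taking a reduced irreducible component, we obtain an integral scheme $B_2$, finite and surjective over $B_1$, on which $N$ is an $\ell$-th power. After changing $M$, we have $M^\ell\simeq\sO(D)$ on $Z_{B_2}$.

Let $Y_2\to Z_{B_2}$ be the corresponding cyclic cover. Since $D$ is \'etale over the base and $\ell$ is invertible, $Y_2\to B_2$ is smooth. Its fibres are geometrically connected, because the cover is totally ramified along $D$. By the Hurwitz formula, the class of $\Omega^1_{Y_2/B_2}$ is the pull-back of $p_1^*\Omega^1_{Y/B}+(1-1/\ell)\Delta$ under the finite morphism $Y_2\to T$. It is ample by Lemma \ref{Nakai}.
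\end{proof}

\section{The semi-stable examples}\label{SecSemi}

We now make the Kodaira--Spencer class of an ample family vanish modulo $p^n$ by a base change.

\begin{lem}\label{Frob}
Let $B$ be an integral, projective and flat $\Z_p$-scheme, and let $n\geq1$. There exist a finite extension $K$ of $\Q_p$, with ring of integers $R$, a projective strictly semi-stable $R$-scheme $B'$, and an alteration $g:B'\to B$, such that the image of $g^*\Omega^1_{B/\Z_p}\to\Omega^1_{B'/R}$ is contained in $p^n\Omega^1_{B'/R}$.
\end{lem}

\begin{proof}
Embed $B$ in a projective space $\PP$ over $\Z_p$. Let $\phi:\PP\to\PP$ be the finite flat morphism which raises the coordinates to the power $p^n$. On the standard affine charts, one sees that $d\phi$ is divisible by $p^n$. Let $B_1$ be a reduced irreducible component of $\phi^{-1}(B)$. It is finite and surjective over $B$. By \cite[Th.~6.5]{dJ96}, it has an alteration $B'\to B_1$ with $B'$ projective and strictly semi-stable over some $R$. The composition $B'\to B\to\PP$ factors through $\phi$, and $\Omega^1_{B/\Z_p}$ is a quotient of $\Omega^1_{\PP/\Z_p}|_B$. The assertion follows.
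\end{proof}

\subsection{}\label{PfSemi}\textit{Proof of Theorem \ref{Existence} {\rm (i)}.}
Let $f:Y\to B$ be an ample family with $B$ of relative dimension $d-1$, and let $g:B'\to B$ be given by Lemma \ref{Frob}. We set
\[ Y'=Y\times_BB',\qquad L'=\Omega^1_{Y'/B'}, \]
and we denote by $G:Y'\to Y$ the projection. Since $Y'$ is smooth over $B'$ with geometrically connected fibres, it is a regular model of relative dimension $d$, strictly semi-stable over $R$. The line bundle $L'$ is the pull-back of the ample line bundle $\Omega^1_{Y/B}$ under the alteration $G$. It therefore satisfies condition a) of \ref{Data}.

By the choice of $g$, the natural map
\[ G^*\Omega^1_{Y/\Z_p}\longrightarrow\Omega^1_{Y'/R}/p^n\Omega^1_{Y'/R} \]
vanishes on the image of $G^*f^*\Omega^1_{B/\Z_p}$. So it factors through a map
\[ \theta':L'\longrightarrow\Omega^1_{Y'/R}/p^n\Omega^1_{Y'/R}. \]
The composition of $\theta'$ with the projection onto $\Omega^1_{Y'/B'}/p^n$ is reduction modulo $p^n$. Hence $\theta'$ is injective on the fibre at every point of the special fibre.

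It remains to identify the target of $\theta'$ with $\LL_{Y'/R}/p^n$. Locally, $Y'$ is \'etale over a hypersurface $t_0\cdots t_e=\varpi$ in $\mathbb{A}^{d+1}_R$, where $\varpi$ is a uniformizer. There $\LL_{Y'/R}$ is the complex $\sO\to\sO^{d+1}$ defined by the differential of the equation. This map is injective on the special fibre, which is reduced and generically smooth. It is therefore injective with $R$-flat cokernel. Thus $\LL_{Y'/R}=\Omega^1_{Y'/R}$ and this sheaf has no $p$-torsion, as required.

Condition b) now holds at any point of the special fibre where $Y'$ is smooth over $R$.
\hfill$\Box$

\section{Passage to an ample line bundle}\label{SecAmple}

The line bundle $L'$ need not be ample, because $g$ may contract curves. We correct it by subtracting a small effective divisor coming from the base, which becomes integral on a tame cover. This step uses embedded resolution, and this is why we take $d=3$.

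\begin{lem}\label{Small}
Let $g:B'\to B$ be as in Lemma \ref{Frob}, with $\dim B=3$. Let $H$ be an ample line bundle on $B$, and let $\varepsilon>0$ be a rational number. There exist a projective alteration $b:B''\to B'$ with $B''$ regular, an effective Cartier divisor $E$ on $B''$, and a generic point $\gamma''$ of the special fibre of $B''$, such that:

{\rm a)} $\varepsilon H-E$ is ample on $B''$;

{\rm b)} $b$ is \'etale at $\gamma''$, and $\gamma''\notin E$.
\end{lem}

\begin{proof}
Let $\beta$ be a generic point of the special fibre of $B$. For dimension reasons, $g^{-1}(\beta)$ is a finite set of generic points of the special fibre of $B'$. Thus $g$ is finite over a neighbourhood of $\beta$. Choose $\gamma\in g^{-1}(\beta)$ and an ample line bundle $A$ on $B'$. For $a\gg0$, the sheaf $g_*(A^{-1})\otimes H^a$ is globally generated. Hence $A^{-1}\otimes g^*H^a$ has a global section which does not vanish at $\gamma$. Its divisor $E_0$ avoids $\gamma$, and $aH-E_0$ is ample.

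The union of $E_0$ and of the special fibre is a closed subset of dimension $2$ of the regular excellent scheme $B'$. By \cite[Th.~1.4 and Cor.~1.5]{CJS20}, there is a sequence $B_1\to B'$ of blow-ups with regular centres lying over this subset, such that its reduced inverse image is an snc divisor $\Sigma$. This morphism is an isomorphism over $\gamma$, which we view as a point of $B_1$. There is an effective exceptional divisor $E_1$ such that $-E_1$ is relatively ample. For $u\gg0$, the divisor $F=uE_0+E_1$ is supported on $\Sigma$, avoids $\gamma$, and $uaH-F$ is ample. Fix an integer $q\geq ua/\varepsilon$ prime to $p$. As $H$ is semi-ample on $B_1$, the class $\varepsilon H-F/q$ is ample.

We make $F$ divisible by $q$ by Kawamata's covering construction \cite[Th.~17]{Ka81}. Let us check that it applies here. Let $D_1,\dots,D_e$ be the components of $F$. Choose a line bundle $M$ on $B_1$ such that all the $M^q(-D_i)$ are very ample. After a finite unramified extension of $R$, which is an \'etale base change and so is harmless, we can choose divisors
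\[ H_{ij}\in|M^q(-D_i)|,\qquad 1\leq i\leq e,\quad 1\leq j\leq3, \]
such that $\Sigma+\sum H_{ij}$ is an snc divisor. They are chosen one at a time, as follows. The snc divisor already constructed contains the special fibre. Its closed strata which lie in the special fibre are smooth projective schemes over the residue field. Choose a hyperplane transversal to all of them, and lift it to $R$. The enlarged divisor has strict normal crossings at every closed point, since all closed points lie in the special fibre. It therefore has strict normal crossings everywhere.

Each divisor $D_i+H_{ij}\in|M^q|$ defines a cyclic cover of $B_1$ of degree $q$. Let $B''$ be a connected component of the normalization of the fibre product of these covers. Let $y$ be a point of $B_1$. If $y\in D_i$, one of the three divisors $H_{ij}$ does not contain $y$, since $\dim B_1=3$. Over the strict henselization at $y$, where units are $q$-th powers, each component of $B''$ is therefore obtained by adjoining $q$-th roots of the equations of those $D_i$ and $H_{ij}$ which contain $y$. These equations are part of a regular system of parameters. Hence $B''$ is regular, and the pull-back of $F$ is $qE$ for an effective Cartier divisor $E$.

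Since $B''\to B_1$ is finite, $\varepsilon H-E$ is ample. The point $\gamma$ lies on no $D_i$ and on no $H_{ij}$, so any point $\gamma''$ above $\gamma$ satisfies b).
\end{proof}

\subsection{}\textit{Proof of Theorem \ref{Existence} {\rm (ii)}.}
We keep the notation of \ref{PfSemi}, with $d=3$. Choose an ample line bundle $H$ on $B$, and a rational number $\varepsilon>0$ such that $\Omega^1_{Y/B}-\varepsilon H$ is ample on $Y$. Let $B''$, $E$ and $\gamma''$ be given by Lemma \ref{Small}. We set
\[ X=Y\times_BB'',\qquad L=\Omega^1_{X/B''}(-E). \]
Since $X$ is smooth over $B''$ with geometrically connected fibres, it is a regular model of relative dimension $3$. The class
\[ L=(\Omega^1_{Y/B}-\varepsilon H)+(\varepsilon H-E) \]
is the restriction of an ample class on $Y\times_{\Z_p}B''$ to the closed subscheme $X$. So $L$ is ample, and satisfies condition a) of \ref{Data}.

Let $h:X\to Y'$ be the projection, and let $\theta$ be the composition
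\[ L\longrightarrow h^*L'\xrightarrow{\ Lh^*\theta'\ }Lh^*\LL_{Y'/R}/p^n\longrightarrow\LL_{X/R}/p^n. \]
Let $x\in X$ be a point above $\gamma''$. Near $x$, the first arrow is an isomorphism because $\gamma''\notin E$, and the last one is an isomorphism because $h$ is \'etale. The point $b(\gamma'')$ is a generic point of the special fibre of the semi-stable scheme $B'$, so $B'$ is smooth over $R$ at this point. Hence $X$ is smooth over $R$ at $x$. Since $\theta'$ is injective on the fibre at $h(x)$, condition b) holds.
\hfill$\Box$

\medskip
Theorem \ref{Main}, Theorem \ref{Degrees} (i) and Corollary \ref{Conseq} are now proved.

\section{The two highest degrees}\label{SecTop}

\subsection{}\label{Inputs}
Let $X$ be a regular model of relative dimension $d\geq2$, and let $L$ be a semi-ample and big line bundle on $X$. Let $F$ be the function field of $X$, $\overline F$ an algebraic closure, and $\sA$ the integral closure of $\sO_X$ in $\overline F$. The sheaf $\sQ=\sA/\sO_X$ has no $p$-torsion, since $X$ is normal. We use the following three results.

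\smallskip
a) We have $H^j(X,L^{-1}\otimes\sA/p)=0$ for $j<d$ \cite[Th.~3.1]{Bh20}. By induction, the same holds with $p^N$ in place of $p$.

b) Let $y$ be algebraic over a complete valued field of characteristic $0$ and residue characteristic $p$. If $v(y'-y)\geq N$ for all conjugates $y'$ of $y$, there is an element $a$ of this field such that $v(y-a)\geq N-p/(p-1)^2$ \cite[Prop.~1]{Ax70}. Note that $p/(p-1)^2\leq2$.

c) A regular ring is a direct summand, as a module, of every finite extension ring \cite{An18}.

\subsection{}\textit{Proof of Theorem \ref{Degrees} {\rm (ii)}.}
Let $N\geq2$. Consider the exact sequence
\[ 0\longrightarrow\sO_X/p^N\longrightarrow\sA/p^N\longrightarrow\sQ/p^N\longrightarrow0. \]
Together with a), it gives $H^0(X,L^{-1}/p^N)=0$ and
\[ H^1(X,L^{-1}/p^N)\simeq H^0(X,L^{-1}\otimes\sQ/p^N). \]
By \eqref{dual}, it remains to show that $p^2\tau=0$ for every section $\tau$ of $L^{-1}\otimes\sQ/p^N$.

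For $\sigma\in\mathrm{Gal}(\overline F/F)$, the endomorphism $\sigma-1$ of $\sA$ factors through a map $\sQ\to\sA$. This map sends $\tau$ into $H^0(X,L^{-1}\otimes\sA/p^N)$, which is zero by a). Let $\gamma$ be a generic point of the special fibre. Trivialize $L$ at $\gamma$, and lift $\tau$ to an element $y\in\sA_\gamma$. Then $\sigma y-y\in p^N\sA_\gamma$ for all $\sigma$.

Fix an extension $v$ to $\overline F$ of the valuation defined by $\gamma$. By b) and the density of $F$ in its completion, there exists $a\in F$ such that $v(y-a)\geq N-2$. Then $a\in\sO_{X,\gamma}$, and $v(\sigma y-a)\geq N-2$ for all $\sigma$. As the Galois group permutes the extensions of the valuation transitively, this means that $y-a\in p^{N-2}\sA_\gamma$. So $p^2\tau$ vanishes at $\gamma$.

The sheaf $\sQ$ is the filtered colimit of the sheaves $\sQ_{X'}=\sO_{X'}/\sO_X$, where $X'$ runs through the normalizations of $X$ in the finite extensions of $F$ contained in $\overline F$. By c), $\sQ_{X'}$ is locally a direct summand of the reflexive $\sO_X$-module $\sO_{X'}$. Hence it is reflexive, and the associated points of $\sQ_{X'}/p^N$ are generic points of the special fibre. Passing to the colimit, we see that a section of $L^{-1}\otimes\sQ/p^N$ which vanishes at all these points is zero. Thus $p^2\tau=0$.
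\hfill$\Box$

\end{document}
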